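# Random walks on conservative particle systems have a velocity in every dimension and at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** A walker on $\mathbb Z^d$ uses one jump law on occupied sites and another on vacant sites of a stationary particle system. We prove a strong law of large numbers with deterministic velocity for symmetric exclusion and for independent random walks, in every dimension and at every density. We prove the same for one-dimensional asymmetric exclusion. For the first two systems the velocity is continuous in the density. In particular, the speed on one-dimensional symmetric exclusion exists and vanishes at the critical density, which answers a question of Conchon-Kerjan, Kious and Rodriguez.

## 1. Introduction

### The model

Let $\mu_0,\mu_1$ be finitely supported probability measures on $\mathbb Z^d$, with means $m_0,m_1$. No ellipticity is assumed. An *environment* is a $\{0,1\}$-valued field $\sigma=(\sigma_t(x))_{t\in\mathbb Z_+,\,x\in\mathbb Z^d}$ whose law is invariant under space and time shifts. Given $\sigma$, the walk is the Markov chain with $X_0=0$ in which $X_{t+1}-X_t$ has law $\mu_{\sigma_t(X_t)}$. We write $\mathbb P$ for the joint law.

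In the main examples $\sigma_t(x)=\mathbf 1\{\eta_t(x)\ge1\}$, where $\eta$ is one of the following systems.

- **SEP.** Nearest-neighbour symmetric exclusion on $\mathbb Z^d$ with any positive rate, started from i.i.d. Bernoulli($\rho$) variables, $\rho\in(0,1)$.
- **IRW.** Independent random walks on $\mathbb Z^d$, started from i.i.d. Poisson($\rho$) variables, $\rho\in(0,\infty)$. Their step law has exponential moments and a nonsingular covariance matrix. It may have a drift.
- **ASEP.** Nearest-neighbour exclusion on $\mathbb Z$ with distinct positive right and left rates $\nu_+,\nu_-$, started from i.i.d. Bernoulli($\rho$) variables, $\rho\in(0,1)$.

### Previous results

Avena and Thomann [2] conjectured from simulations that a walk on one-dimensional exclusion obeys a law of large numbers at every density. The best results known to me are the following.

*Dimension one, nearest-neighbour walker.*

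- Hilário, Kious and Teixeira [10] proved the law of large numbers for SEP and symmetric IRW at all but at most two densities.
- Conchon-Kerjan, Kious and Rodriguez [7] reduced the exceptions to one critical density $\rho_c$. Their first open question asks whether the speed exists at $\rho_c$ and whether it vanishes there. They note that continuity at $\rho_c$ is open even in the self-dual case.
- Conchon-Kerjan and Palaniappan [8] treated drifting IRW at all but one density, and a general class at all but countably many densities. They leave the critical density and ASEP open.
- For ASEP the law of large numbers is known under a strong ballisticity assumption [1].

*Higher dimensions.*

- For IRW the law of large numbers is known at high density under a drift assumption [5]. Bethuelsen and Völlering [4] proved it at all densities when $d\ge5$, and observe that new methods are needed for $d\le2$.
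- For SEP there are perturbative bounds on the empirical velocity [14]. I know of no non-perturbative law of large numbers.

### New results

Call a sequence *negligible* if it is $O(n^{-K})$ for every $K$. The symbol $\varepsilon_n$ denotes a negligible sequence that may change from line to line.

**Condition (D).** There are $b\in\mathbb R^d$, $\gamma\in(1/2,1)$ and a negligible sequence $\alpha_n$ with the following property. Let $u$ be a unit vector and $y\in\mathbb R$. Among the variables $\sigma_t(x)$ with $t\le n$ and $|x|\le n^2$, let $A$ be determined by those with $u\cdot(x-bt)\le y$, and $B$ by those with $u\cdot(x-bt)\ge y+n^\gamma$. Then
$$|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|\le\alpha_n .$$

This is a form of the lateral decoupling of [10]. It requires no mixing in time and no density parameter.

**Theorem 1.** *Under (D) there is a deterministic $\theta\in[0,1]$ such that, almost surely,*
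$$X_n/n\to v=\theta m_1+(1-\theta)m_0 .$$

**Theorem 2.** *SEP and IRW in every dimension, and ASEP, satisfy (D) at every density. Hence the walk has a deterministic velocity for all $\mu_0,\mu_1$.*

**Theorem 3.** *For SEP and IRW in every dimension, $\rho\mapsto v(\rho)$ is continuous on the open interval of densities.*

Consider one-dimensional SEP and a nearest-neighbour walker who steps right with probability $p_\bullet$ on particles and $p_\circ$ on holes, where $0<p_\circ<p_\bullet<1$. By [7, Theorem 1.2], the speed is negative for $\rho<\rho_c$ and positive for $\rho>\rho_c$. Theorems 2 and 3 therefore give:

**Corollary 4.** *If $\rho_c\in(0,1)$, then $X_n/n\to0$ almost surely at density $\rho_c$.*

We do not address fluctuations, or recurrence at $\rho_c$.

### Method

Holmes and Salisbury [11] encode a walk in a static two-valued i.i.d. environment as a path in a planar arrow field, indexed by the numbers of steps of each type. Two bi-infinite streams of steps make this field stationary, and its paths cannot cross, whatever $d$ is. They use this to show that a limit already known to exist is deterministic. An earlier one-sided form of their coupling was applied to spin-flip environments in [3].

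Here the existence of the limit is the problem. We show that reflected crossing times in the arrow field are nearly superadditive in distribution. A Laplace-transform version of the Kesten–Hammersley variance argument [9] then gives almost sure convergence. We never perturb the density to gain independence, so no exceptional densities arise.

## 2. The count lattice

If $m_0=m_1$, then $X_n-nm_0$ is a martingale with bounded increments and the velocity is $m_0$. So assume $m_0\ne m_1$, assume (D), and put
$$\ell=\frac{m_1-m_0}{|m_1-m_0|^2},\qquad c=\ell\cdot(b-m_0),\qquad \kappa=|c|+|1-c|.$$

Let $\xi=(\xi^0,\xi^1)$ consist of two independent i.i.d. sequences indexed by $\mathbb Z$, with laws $\mu_0,\mu_1$, independent of $\sigma$. Define $S^i_0=0$ and $S^i_{k+1}-S^i_k=\xi^i_k$ for $k\in\mathbb Z$. For a *point* $(k,t)\in\mathbb Z\times\mathbb Z_+$, whose *time* is $t$, set
$$\Phi(k,t)=S^1_k+S^0_{t-k},\qquad a(k,t)=\sigma_t(\Phi(k,t)),\qquad h(k,t)=k-ct .$$
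We call $a$ the *arrow* and $h$ the *height*. Note that
$$\ell\cdot(\Phi(k,t)-bt)-h(k,t)=\ell\cdot(S^1_k-km_1)+\ell\cdot\big(S^0_{t-k}-(t-k)m_0\big).\tag{1}$$

The arrow field is stationary. Indeed, $\Phi(z+\cdot)-\Phi(z)$ is the map $\Phi$ built from shifted streams. Given the streams, the environment shifted by $\Phi(z)$ and by the time of $z$ has its original law.

For any $\{0,1\}$-valued field $a'$, an $a'$-*path* moves from $(k,t)$ to $(k+a'(k,t),t+1)$. Each step changes its height by $1-c$ or $-c$. Induction gives the following rule.

**Comparison.** If $a'\le a''$ and an $a'$-path is at or below an $a''$-path at some time, then it remains so.

We call $a$-paths *free*. Let $(M_n,n)$ be the free path from the origin, and put $H_n=M_n-cn$. The process $\Phi(M_n,n)$ always takes the next unused step from the stream selected by the environment. So we may take $X_n=\Phi(M_n,n)$. By the strong law for the streams, Theorem 1 follows once $H_n/n$ converges almost surely to a constant $\lambda$, with $\theta=c+\lambda$.

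Write $z\preceq z'$ if $z'-z=(k,t)$ with $0\le k\le t$. Every path is increasing in this order.

**Lemma 5.** *Fix $\beta\in(\gamma,1)$. Let $0\preceq e\preceq z$, where $z$ has time at most $n$, and let $y\in\mathbb R$. Suppose that*

- *$A$ is determined by arrows at points $0\preceq\zeta\preceq e$ with $h(\zeta)\le y$;*
- *$B$ is determined by arrows at points $\zeta\succeq z$ of time at most $n$ with $h(\zeta)\ge y+n^\beta$.*

*Then $|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|\le\varepsilon_n$, uniformly in these choices.*

*Proof.* By Hoeffding's inequality, outside an event of negligible probability, (1) is at most $n^\gamma$ in absolute value for all $0\le k\le t\le n$. For such streams and large $n$, condition (D) with $u=\ell/|\ell|$ gives
$$|\mathbb P(A\cap B\mid\xi)-\mathbb P(A\mid\xi)\mathbb P(B\mid\xi)|\le\alpha_n .$$
The variable $\mathbb P(A\mid\xi)$ depends only on $\Phi(\zeta)$ for $0\preceq\zeta\preceq e$. By spatial shift invariance of $\sigma$, the variable $\mathbb P(B\mid\xi)$ depends only on $\Phi(\zeta)-\Phi(z)$ for $\zeta\succeq z$. These two families use disjoint stream variables, so they are independent. Take expectations. ∎

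### Reflected paths

The *up-reflected path* from $z$ follows the field $\max(a,\mathbf 1\{h<h(z)\})$. For $L>0$, let $T_L(z)\in\{1,2,\dots,\infty\}$ be the number of steps it takes to reach height at least $h(z)+L$.

The *down-reflected path* from $z$ follows $\min(a,\mathbf 1\{h\le h(z)\})$. Let $T_L^-(z)$ be the number of steps it takes to reach height at most $h(z)-L$.

The laws of these times do not depend on $z$, and we omit $z$ when it is the origin. Exchanging the labels $0$ and $1$ replaces $(k,c,h)$ by $(t-k,1-c,-h)$ and exchanges $T$ with $T^-$. So each statement below has a mirror image.

The following facts come directly from the definitions and comparison.

- **(R1)** The up-reflected path from $z$ is at or above the free path from $z$. If $c<1$, its height never falls below $h(z)-1$. If $c\ge1$, then $T_L=\infty$.
- **(R2)** If a free path stays at heights in $[h(z),h(z)+L)$ for $t$ steps from the time of $z$, then $T_L(z)>t$.
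- **(R3)** If $U=T^-_L<\infty$, the down-reflected path from the origin is free on a final time interval $[s,U]$. This segment starts at height at least $-\kappa$, stays in $(-L,0]$ before time $U$, and ends at height at most $-L$.

For (R3), take the least $s$ such that the height is nonpositive throughout $[s,U]$.

**Lemma 6 (superadditivity).** *Fix $\beta\in(\gamma,1)$. Let $L_1,\dots,L_r>0$ and $L\ge\sum_i(L_i+n^\beta)$. Let $T^{(1)},\dots,T^{(r)}$ be independent, with $T^{(i)}$ distributed as $T_{L_i}$. Then, uniformly in these choices and in $0\le s\le n$,*
$$\mathbb P(T_L\le s)\le\mathbb P\big(T^{(1)}+\dots+T^{(r)}\le s\big)+\varepsilon_n .$$

*Proof.* We may assume that $c<1$ and that $n$ is large. Put $g=\lfloor n^\beta/(2\kappa)\rfloor$ and $z_1=0$. Follow the up-reflected path from $z_i$ until it has gained height $L_i$. Call the endpoint $e_i$ and its time $V_i$. Then take $g$ forced steps of type $1$, to $z_{i+1}=e_i+(g,g)$. If a stage never ends, its time and all later times $V_i$ are infinite.

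By comparison, this composite path is at or above the up-reflected path from the origin. Up to time $V_r$ its height is less than $\sum_i(L_i+\kappa+\kappa g)\le L$. Hence $T_L\ge V_r$. Since $V_r\ge r$, we may assume $r\le n$.

The event $\{e_i=e\}$ is determined by arrows at points $0\preceq\zeta\preceq e$ of height at most $h(e)$. For $z=e+(g,g)$, the event $\{T_{L_{i+1}}(z)=j\}$ is determined by arrows at points $\zeta\succeq z$ of height at least $h(z)=h(e)+(1-c)g$. This is because the reflected path never reads an arrow below its starting height. Lemma 5, with an exponent between $\gamma$ and $\beta$, gives
$$\big|\mathbb P\big(e_i=e,\ T_{L_{i+1}}(z)=j\big)-\mathbb P(e_i=e)\,\mathbb P(T_{L_{i+1}}=j)\big|\le\varepsilon_n$$
whenever the time of $z$ plus $j$ is at most $n$.

Put $V_i'=T^{(1)}+\dots+T^{(i)}+(i-1)g$ and
$$D_i=\sum_{t\le n}|\mathbb P(V_i=t)-\mathbb P(V_i'=t)|.$$
Then $D_1=0$, and summing over $e$ and $j$ gives $D_{i+1}\le D_i+(n+1)^3\varepsilon_n$. So $D_r$ is negligible, and the lemma follows. ∎

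## 3. Proof of Theorem 1

Say that $Y_j\to y\in[0,\infty]$ *completely* if $\sum_j\mathbb P(Y_j\notin O)<\infty$ for every neighbourhood $O$ of $y$. This property depends only on the marginal laws, and it implies almost sure convergence.

**Proposition 7.** *There is a constant $\tau\in[1/\kappa,\infty]$ such that $2^{-j}T_{x2^j}\to\tau x$ completely for every $x>0$. Moreover, $T_L/L\to\tau$ almost surely.*

*Proof.* Fix $\gamma<\beta<\beta'<1$. For large $j$ put
$$L_j(x)=x2^j-2^{\beta'j},\qquad n_j=j^22^j,\qquad Z_j=\exp\big(-2^{-j}T_{L_j(x)}\big).$$
For large $j$ we have $L_{j+1}(x)\ge2(L_j(x)+n_j^\beta)$. Apply Lemma 6 with $r=2$ and $n=n_j$ in the identity
$$\mathbb Ee^{-uT}=\int_0^\infty ue^{-us}\,\mathbb P(T\le s)\,ds,\qquad u=2^{-j-1}.$$
With the summable errors $\delta_j=\varepsilon_{n_j}+e^{-j^2/2}$, this gives
$$\mathbb EZ_{j+1}\le\big(\mathbb E\sqrt{Z_j}\big)^2+\delta_j=\mathbb EZ_j-\operatorname{Var}\sqrt{Z_j}+\delta_j .\tag{2}$$
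Hence $\sum_j\operatorname{Var}\sqrt{Z_j}<\infty$. Also $\mathbb EZ_j+\sum_{i\ge j}\delta_i$ is nonincreasing from some $j_0$ on. Define $\tau(x)\in[0,\infty]$ by
$$e^{-\tau(x)}=\lim_j\mathbb EZ_j=\inf_{j\ge j_0}\Big(\mathbb EZ_j+\sum_{i\ge j}\delta_i\Big).\tag{3}$$
Then $\mathbb E\sqrt{Z_j}\to e^{-\tau(x)/2}$. By Chebyshev's inequality, $2^{-j}T_{L_j(x)}\to\tau(x)$ completely.

We show that $\tau(x)$ is linear in $x$. It is nondecreasing. Since $L_j(x+y)=L_j(x)+L_j(y)+2^{\beta'j}$, Lemma 6 gives $\tau(x+y)\ge\tau(x)+\tau(y)$. If $x<x'$, then $L_j(2^ix)\le L_{j+i}(x')$ for large $j$. Therefore, for all $y>0$ and large $i$,
$$\lfloor 2^ix/y\rfloor\,\tau(y)\le\tau(2^ix)\le2^i\tau(x').$$
Let $i\to\infty$ and then $x\uparrow x'$. We get $\tau(y)/y\le\tau(x')/x'$ for all $x',y>0$. So $\tau(x)=\tau x$ for a constant $\tau$, and $\tau\ge1/\kappa$ because $T_L\ge L/\kappa$.

Both assertions now follow from monotonicity of $T_L$ in $L$. For the first, use $L_j(x)\le x2^j\le L_j(x')$, valid for $x'>x$ and large $j$. For the second, use finer and finer finite grids of values $x\in[1,2]$. ∎

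Put $\lambda_+=1/\tau$, and define $\lambda_-$ in the same way from $T^-$. By (R1), $H_n\ge L$ implies $T_L\le n$. So, almost surely,
$$-\lambda_-\le\liminf_n H_n/n\le\limsup_n H_n/n\le\lambda_+ .\tag{4}$$

**Lemma 8.** *If $\lambda_+>0$, then $H_n/n\to\lambda_+$ almost surely.*

*Proof.* Here $\tau<\infty$ and $c<1$. Fix $x>0$ and $0<\delta<\tau x$. Put $N=2^j$ and $g=\lceil\delta N\rceil$. Let $z=(-g,0)$, and let $z'$ be the point at time $g$ with height in $[-g+1,-g+2)$. Let $\pi,\pi'$ be the up-reflected paths from $z,z'$. By stationarity and complete convergence, almost surely as $j\to\infty$,
$$U:=T_{xN}(z)=\tau xN+o(N),\qquad T_{xN-2}(z')=\tau xN+o(N).$$

Suppose that $\pi$ has height below $-g$ at some time in $[g,U]$. By (R1) it is then below $\pi'$, and by comparison it stays at or below $\pi'$. Hence $g+T_{xN-2}(z')\le U$, which is impossible for large $j$.

So for large $j$ the path $\pi$ is free during $[g,U]$. At time $g$ its first coordinate is at most $0\le M_g$. Comparison gives $H_U\ge xN-g$.

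Since $H$ is $\kappa$-Lipschitz and $\delta$ is arbitrary, for each $y=\tau x>0$ we get, almost surely,
$$\liminf_j\frac{H_{\lfloor y2^j\rfloor}}{y2^j}\ge\frac1\tau .$$
Finite grids of values $y\in[1,2]$ and the Lipschitz bound give $\liminf_nH_n/n\ge\lambda_+$. Combine this with (4). ∎

By symmetry, $\lambda_->0$ implies $H_n/n\to-\lambda_-$. So at most one of $\lambda_\pm$ is positive. If neither is, (4) gives $H_n/n\to0$. In all cases
$$H_n/n\to\lambda:=\lambda_+-\lambda_-\quad\text{almost surely.}$$
This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We construct SEP by stirring: the contents of adjacent sites are exchanged at the rings of independent Poisson clocks. Let $W$ be the motion, started at $0$, of one stirring label in SEP or of one particle in IRW. Let $b=\mathbb EW_1$, so that $b=0$ for SEP. For every $\gamma>1/2$, standard exponential bounds give
$$\mathbb P\Big(\sup_{t\le n}|W_t-bt|\ge n^\gamma/3\Big)\le\varepsilon_n .\tag{5}$$
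Let $A,B$ be as in (D) and put $g=n^\gamma$. These events involve only polynomially many space-time points.

**SEP.** Suppress the clocks on edges joining $\{u\cdot x<y+g/2\}$ to its complement. The two sides become independent. Trace the stirring backwards from each point involved in $A$ or $B$. By (5), outside an event of negligible probability, none of these trajectories touches a suppressed edge. In that case $\mathbf 1_A$ and $\mathbf 1_B$ are unchanged.

**IRW.** Split the particles into two independent families according to whether they start in $\{u\cdot x<y+g/2\}$. At each point involved in $A$ or $B$, the expected number of particles from the opposite family is at most $\rho\max_{t\le n}\mathbb P(|W_t-bt|\ge g/2)$. So, outside an event of negligible probability, $A$ and $B$ can be computed from separate families.

Thus SEP and IRW satisfy (D) for every $\gamma\in(1/2,1)$, uniformly over compact sets of densities.

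**ASEP.** Take $b=(\nu_+-\nu_-)(1-2\rho)$ and $\gamma=0.8$. Two configurations that differ at one site, run with the same clocks, always differ at exactly one site, the *second-class particle*. Let $Q_t$ be its displacement when the other sites start i.i.d. Bernoulli($\rho$). We use the following weak form of the tail estimate of Landon and Sosoe [12]: for some $C,\delta>0$,
$$\mathbb P(|Q_t-bt|\ge t^{3/4})\le Ce^{-t^\delta}.$$
For $t\le\sqrt n$ we can instead bound the number of jumps by a Poisson variable. Together these give, for some $\delta'>0$,
$$\max_{t\le n}\mathbb P(|Q_t-bt|\ge g/4)\le Ce^{-n^{\delta'}}.\tag{6}$$

The process up to time $n$ is a function of independent inputs. Attach $\eta_0(x)$ to $(x,0)$, and attach the clocks on $\{x,x+1\}$ during $(s-1,s]$ to $(x,s)$. Let $I_{x,s}(A)$ be the probability that resampling this input changes $\mathbf 1_A$. The martingale decomposition of covariance, with the Cauchy–Schwarz and Jensen inequalities, gives
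$$|\operatorname{Cov}(\mathbf 1_A,\mathbf 1_B)|\le\sum_{x,s}\big(I_{x,s}(A)\,I_{x,s}(B)\big)^{1/2}.$$

An input with $|x|>2n^2$ matters only if a chain of at least $|x|/2-1$ consecutive edges rings in order by time $n$. These inputs contribute a negligible total.

There remain $O(n^3)$ inputs. In the coordinate $x-bs$, each is at distance at least $g/2$ from the region of $A$ or from that of $B$. It suffices to show that its influence on that event is negligible.

Resample the input at $(x,s)$ and put $m=\lceil\log^2n\rceil$. Outside an event of negligible probability, the two configurations at time $s$ agree off $[x-m,x+m]$. Join them by single-site changes inside this window, and run all these configurations with the same later clocks. The original two processes can differ only at the positions of the resulting second-class particles.

Take a union bound over the at most $e^{Cm}$ choices of a filling of the window and a changed site. For a fixed choice, the configuration is independent of the later clocks. Its law is the Bernoulli product measure conditioned on an event of probability at least $e^{-Cm}$. By (6), the probability that any of these particles deviates by $g/4$ from velocity $b$ at an integer time up to $n$ is at most $Cne^{2Cm-n^{\delta'}}$, which is negligible. Since $m+g/4<g/2$, this proves (D). ∎

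## 5. Two estimates along the drift

From now on $\eta$ is SEP or IRW. Then $b,\ell,c$ do not depend on $\rho$, and we use Lemmas 5 and 6 with $\beta=0.501$. Constants are uniform over compact sets of densities unless stated otherwise.

The Berry–Esseen theorem gives, for $R\ge1$,
$$\sup_y\mathbb P(|\ell\cdot W_t-y|\le R)\le CR/\sqrt t .\tag{7}$$

Continuity requires control of traps that travel with the particles. The next lemma shows that a rare trap is unlikely to occur twice.

**Lemma 9.** *Let $t\le n^{0.98}$ and $s_2\ge s_1+t+n/3$. For $i=1,2$, let $A_i$ be determined by $\sigma$ on a set $E_i$ of at most $n^2$ space-time points $(x,s)$ with $s\in[s_i,s_i+t]$. Suppose that $\ell\cdot(x-bs)$ varies by at most $n^{0.495}$ on each $E_i$. Then for every $K$,*
$$\mathbb P(A_1\cap A_2)\le C_K\Big[\big(\mathbb P(A_1)\mathbb P(A_2)\big)^{3/4}+n^{-K}\Big].$$

*Proof.* Put $F_1=\mathbb P(A_1\mid\eta_{s_1+t})$, $F_2=\mathbb P(A_2\mid\eta_{s_2})$ and $T=s_2-s_1-t$. By the Markov property,
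$$\mathbb P(A_1\cap A_2)=\langle F_1,P_TF_2\rangle,$$
where $P_T$ is the semigroup on $L^2$ of the stationary product measure.

*Localisation.* Let $\Lambda_2$ be the set of sites within distance $n^{0.495}$ of $x-b(s-s_2)$ for some $(x,s)\in E_2$. By (5), deleting all particles outside $\Lambda_2$ at time $s_2$ changes $\mathbf 1_{A_2}$ with negligible probability. Define $\Lambda_1$ likewise with $s_1+t$ in place of $s_2$. The same argument applies to it, because the time-reversed system is of the same kind with steps negated.

So, at negligible cost in $L^1$, we may assume that each $F_i$ is a $[0,1]$-valued function of the coordinates in $\Lambda_i$. By (7),
$$r:=\max_{i,\pm}\ \sup_x\mathbb P(x\pm W_T\in\Lambda_i)\le Cn^{-0.005}.$$

*High degrees.* Let $\psi_0=1,\psi_1,\dots$ be the orthonormal polynomials of the one-site law; for SEP there are only two. Let $\mathcal H_j$ be the closed span of the products $\prod_x\psi_{j_x}(\eta(x))$ with $\sum_xj_x=j$. The semigroup preserves $\mathcal H_j$ and acts on it as a $j$-particle transition kernel, by the following standard dualities.

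- For SEP, $\mathcal H_j$ is $\ell^2$ of the $j$-element sets, and the kernel is that of $j$ stirring labels. By Liggett's inequality [13, Proposition VIII.1.7], the probability that all the labels lie in a given set at time $T$ is at most the corresponding probability for independent walks.
- For IRW, $\mathcal H_j$ is the symmetric part of $\ell^2((\mathbb Z^d)^j)$, and the kernel is that of $j$ independent walks. To see this, expand the generating functions $G_\varphi=\prod_x(1+\varphi(x))^{\eta(x)}e^{-\rho\varphi(x)}$ in powers of $\varphi$. They satisfy $\langle G_\varphi,G_{\varphi'}\rangle=e^{\rho\langle\varphi,\varphi'\rangle}$ and $P_TG_\varphi=G_{\mathbb E\varphi(\cdot+W_T)}$.

In both cases the kernel restricted to configurations in $\Lambda_1$ and $\Lambda_2$ has row and column sums at most $r^j$. By the Schur test its norm is at most $r^j$. Writing $F^{\le J}$ for the projection onto degrees at most $J$, we get
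$$\langle F_1,P_TF_2\rangle\le\|F_1^{\le J}\|_2\,\|F_2^{\le J}\|_2+r^{J+1}.\tag{8}$$

*Low degrees.* We use the usual induction for Bonami's inequality [6]. Put $B=4\sum_{1\le i\le J}\|\psi_i\|_4^2$. We claim that $\|G\|_4^2\le B^j\|G\|_2^2$ for every polynomial $G$ of degree at most $j\le J$.

Single out one coordinate $x$ and write $G=G_0+R$ with $R=\sum_{i\ge1}\psi_i(\eta(x))G_i$, where no $G_i$ depends on $\eta(x)$. Since $\mathbb EG_0^3R=0$ and $4|G_0R^3|\le2G_0^2R^2+2R^4$,
$$\mathbb EG^4\le\mathbb EG_0^4+8\,\mathbb EG_0^2R^2+3\,\mathbb ER^4\le\big(\|G_0\|_4^2+4\|R\|_4^2\big)^2 .$$
Also $4\|R\|_4^2\le B\sum_{i\ge1}\|G_i\|_4^2$, and these $G_i$ have degree at most $j-1$. The claim follows by induction on the number of coordinates.

For a local $F$ with values in $[0,1]$, Hölder's inequality now gives
$$\|F^{\le J}\|_2^2=\langle F,F^{\le J}\rangle\le(\mathbb EF)^{3/4}B^{J/2}\|F^{\le J}\|_2 .$$
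Insert this in (8) with $J\ge200K$. ∎

**Lemma 10.** *Uniformly over deterministic sequences $(x_s)$, the probability that $\sigma_s(x_s)$ is constant on $0\le s<n$ is negligible.*

*Proof.* Consider $N=\lfloor n^{0.1}\rfloor$ of these points, at times spaced by $\lfloor n^{0.9}\rfloor$. By (7), given the past at one of these times, a given particle or label visits a specified later point with probability at most $Cn^{-0.45}$.

For SEP, each successive point therefore carries a previously unseen label with conditional probability at least $1/2$. Its value is then a fresh Bernoulli($\rho$) variable. The required probability is exponentially small in $N$.

For IRW, count at each point the particles that visit it and none of the other $N-1$ points. These counts are independent Poisson variables with means in $[\rho/2,\rho]$. So for some $\delta>0$, outside an event of negligible probability, at least one count is positive and at least $\delta N$ counts vanish.

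Let $D$ be the total number of visits made by particles that visit two or more of the points. The expected number of particles making exactly $j$ visits is at most $\rho N(Cn^{-0.35})^{j-1}$. By the exponential formula for Poisson processes,
$$\mathbb Ee^D\le\exp\Big(\sum_{j\ge2}\rho N(Cn^{-0.35})^{j-1}e^j\Big)=O(1).$$
Thus $\mathbb P(D\ge\delta N)$ is negligible. Outside these events, some point is occupied and some point is vacant. ∎

## 6. Proof of Theorem 3

In the monotone coupling of densities $\rho$ and $\rho'$, a given arrow differs with probability at most $|\rho-\rho'|$. So events involving finitely many arrows have probabilities continuous in $\rho$.

It follows that $\mathbb E_\rho Z_j$ is continuous, since $Z_j$ is a uniform limit of functions of finitely many arrows. The errors in (3) are locally uniform in $\rho$. Hence $e^{-\tau}$ is upper semicontinuous, and so is $\lambda_+$. The same holds for $\lambda_-$.

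This proves that $\lambda$ is continuous wherever $\lambda_+=\lambda_-=0$. Lemmas 9 and 10 are unaffected by exchanging the labels, so it remains to treat a density $\rho_0$ with $\lambda_+(\rho_0)>0$. Since $\lambda\le\lambda_+$, with equality at $\rho_0$, the function $\lambda$ is upper semicontinuous at $\rho_0$. We must prove lower semicontinuity.

Put
$$w(t)=t^{0.503},\qquad q(t)=\mathbb P\Big(\min_{s\le t}H_s\le-w(t)\Big).$$

**Proposition 11.** *If $\lambda_+(\rho_0)>0$, there are a neighbourhood $\mathcal U$ of $\rho_0$ and a constant $C$ such that*
$$\mathbb P(H_t<1)+q(t)\le Ct^{-100}\qquad\text{for all }t\ge1,\ \rho\in\mathcal U .$$

*Proof.* We have $c<1$. If $c<0$, then $H_t\ge|c|t$ and there is nothing to prove. If $c=0$, then $q=0$, and $H_t<1$ means that $\sigma_s(S^0_s)=0$ for all $s<t$. Lemma 10 then applies, conditionally on the streams. So assume $0<c<1$.

Let $A(z,t)$ be the event that some free path stays at heights in $[h(z),h(z)+6w(t))$ for $t$ steps from the time of $z$. It depends only on the arrows in that strip. Put
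$$p(t)=\mathbb P(A(0,t)),\qquad f(t)=\mathbb P(H_t<6w(t)).$$
By comparison and (R2),
$$p(t)\le f(t),\qquad p(t)\le\mathbb P(T_{6w(t)}>t).\tag{9}$$
Lemma 6 for $T^-$, with $\lfloor n^{0.001}/2\rfloor$ pieces of length $n^{0.502}$, gives the implication
$$\mathbb P\big(T^-_{n^{0.502}}\le n\big)\le\tfrac12\quad\Longrightarrow\quad q(n)\le\varepsilon_n ,\tag{10}$$
locally uniformly in $\rho$.

**Step 1: a tail bound at $\rho_0$.** We claim that for all large real $t$ and all $L\ge t^{0.502}$,
$$\mathbb P(T_L>t)\le8\tau L/t .\tag{11}$$
Put $r=\lfloor t/(4\tau L)\rfloor$. The claim is trivial if $r=0$. Otherwise Proposition 7 and Lemma 6 give
$$\tfrac34\le\mathbb P(T_{t/(2\tau)}\le t)\le\mathbb P(T_L\le t)^r+\tfrac14 .$$
So $\mathbb P(T_L>t)\le1/r$, which implies (11).

**Step 2: $q$ is negligible at $\rho_0$.** Let $\mathcal B(w,t)$ be the statement $\mathbb P(T_w^-\le2t)\le1/2$. It remains true if $w$ increases or $t$ decreases. We claim that there are $t_0,J_0>1$ such that, whenever $t\ge t_0$, $w\ge t^{0.502}$ and $J:=t/w\ge J_0$,
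$$\mathcal B(w,t)\quad\Longrightarrow\quad\mathcal B(J^{0.1}w,\,J^{0.5}t).\tag{12}$$

Put $L=J^{0.1}w$ and $r=\lfloor J^{0.1}/3\rfloor$. By Lemma 6 and $\mathcal B(w,t)$,
$$\mathbb P(T^-_{L-\kappa-2}\le2t)\le2^{-r}+\varepsilon_{\lceil2t\rceil}.$$
Suppose that $U=T_L^-\le2J^{0.5}t$, and take the free segment on $[s,U]$ given by (R3). Put $t'=\lfloor t\rfloor$ and $i=\lfloor s/t'\rfloor$. There are at most $3J^{0.5}$ possible values of $i$, and two cases.

- Suppose $U>(i+2)t'$. Let $z$ be the point at time $(i+1)t'$ with height in $(-L-1,-L]$. Then (R2) gives $T_{L+2}(z)>t$.
- Suppose $U\le(i+2)t'$. Let $z$ be the point at time $it'$ with height in $(-\kappa-2,-\kappa-1]$. The down-reflected path from $z$ always has height at most $-\kappa$. So it is at or below the segment at time $s$, and it stays so until time $U$. Hence $T^-_{L-\kappa-2}(z)\le2t$.

By a union bound and (11),
$$\mathbb P(T^-_L\le2J^{0.5}t)\le3J^{0.5}\big(CJ^{-0.9}+2^{-r}+\varepsilon_{\lceil2t\rceil}\big).$$
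Since $J\le t$, this is at most $1/2$ when $t_0$ and $J_0$ are large. This proves (12).

Because $\lambda_-(\rho_0)=0$, Proposition 7 gives $\mathcal B(w,J_0w)$ for all large $w$. Iterate (12) from such a pair. Each iteration increases $t$ and $J$, and multiplies $t/w^2$ by $J^{0.3}$. So eventually $w<t^{0.502}$. Hence $\mathcal B(t^{0.502},t)$ holds for some arbitrarily large values of $t$.

For such a $t$, (12) gives $\mathcal B(t^{0.5518},t^{1.249})$. This implies $\mathcal B(s^{0.502},s)$ for all $s\in[t^{1.1},t^{1.249}]$. Repeat with $t^{1.1}$ in place of $t$. The resulting intervals overlap because $1.1^2<1.249$. So $\mathcal B(s^{0.502},s)$ holds for all large $s$, and (10) shows that $q$ is negligible at $\rho_0$.

**Step 3: a recursion, locally uniform in $\rho$.** We claim that for $t=\lfloor n^{0.98}\rfloor$ and every $K$,
$$f(n)\le C_K\big(n^2q(t)+n^{0.08}p(t)^{3/2}+n^{-K}\big).\tag{13}$$

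Let $n$ be large, and put $w=w(t)$ and $N=\lfloor n/t\rfloor$. Outside an event of probability at most $(n+1)^2q(t)$, the process $H$ does not decrease by $w$ over any subinterval of $[0,n]$ of length at most $t$. Suppose that this holds and that $H_n<6w(n)$. Then
$$H_{Nt}<6w(n)+w\le Nw/2 .$$
Each of the $N$ increments $H_{(i+1)t}-H_{it}$ exceeds $-w$. So at least half of them are at most $2w$, and $|H_{it}|\le2Nw$ for all $i\le N$.

During a block whose increment is at most $2w$, the height stays in $(H_{it}-w,H_{it}+3w)$. Hence $A(z,t)$ occurs for the point $z$ at time $it$ with height in $[yw,yw+1)$, for some integer $|y|\le3N$. The first and last such blocks are separated by a time gap of at least $n/3$. Thus two events $A=A(z,t)$ and $A'=A(z',t)$ occur with this separation, for one of at most $CN^4\le Cn^{0.08}$ deterministic pairs $(z,z')$.

Fix such a pair. All points $(k,s)$ in the two strips have height $O(Nw)=o(n)$, so
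$$k=cs+o(n),\qquad s-k=(1-c)s+o(n).$$
Since $0<c<1$, the increments of $\Phi$ within the two strips use disjoint stream variables. As in Lemma 5, $\mathbb P(A\mid\xi)$ and $\mathbb P(A'\mid\xi)$ are therefore independent. Each has mean $p(t)$.

The increments within one strip involve $O(t)$ stream variables, and $w\le n^{0.493}$. By (1) and Hoeffding's inequality, $\ell\cdot(\Phi(k,s)-bs)$ varies by at most $n^{0.495}$ on each strip, outside an event of negligible probability. Apply Lemma 9 conditionally on $\xi$, and then use independence and Jensen's inequality:
$$\mathbb P(A\cap A')\le C_K\big(p(t)^{3/2}+n^{-K-1}\big).$$
Summing over the pairs proves (13).

**Step 4: $f$ is negligible at $\rho_0$.** By (9) and (11), $p(t)=O(t^{-0.497})$. Suppose that $p(t)=O(t^{-\alpha})$ with $\alpha\ge0.4$. Then Step 2 and (13) give
$$p(n)\le f(n)=O(n^{0.08-1.47\alpha})=O(n^{-1.2\alpha}).$$
Iterating shows that $f$ is negligible.

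**Step 5: nearby densities.** Consider the inequalities
$$f(t)\le t^{-100},\qquad q(t)\le t^{-200}.\tag{14}$$
We show that (14) at $t=\lfloor n^{0.98}\rfloor$ implies (14) at $n$ for all $n\ge n_0$, where $n_0$ is uniform over a compact neighbourhood of $\rho_0$.

The bound on $f(n)$ follows from (13) with $K=200$.

For $q(n)$, take a union bound over the points $z\succeq0$ of time at most $n$. With probability at least $1/2$, the free path from each such point gains height over its first $t$ steps, and does not fall $w(t)$ below its start during them. By concatenation, no such path falls $w(t)$ below its start by time $n$. Since $n^{0.502}-\kappa>w(t)$, (R3) then gives $T^-_{n^{0.502}}>n$. So (10) yields $q(n)\le n^{-200}$.

By Steps 2 and 4, we can choose $n_1\ge n_0$ so that (14) holds strictly at $\rho_0$ for $\lfloor n_1^{0.98}\rfloor\le t\le n_1$. These finitely many inequalities involve finitely many arrows, so they hold on a neighbourhood $\mathcal U$ of $\rho_0$. By induction, (14) holds on $\mathcal U$ for all $t\ge n_1$. ∎

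### Lower semicontinuity

We compare expected displacements at times $n$ and $2n$. A dyadic comparison is also used in [7], but here the density stays fixed.

Let $\rho\in\mathcal U$ and let $n$ be large. Put
$$t=\lceil n^{0.3}\rceil,\qquad G=\lceil n^{0.6}\rceil,\qquad g=Gt,\qquad \Delta=\big(\max(0,\lfloor cg+G\rfloor),\,g\big).$$
Then $h(\Delta)\ge G-1$, and $0\preceq\Delta$ because $c<1$.

Let $\mathcal G$ be the event that, from every point $z\succeq0$ of time at most $2n$, the free path

- gains height at least $1$ over its first $t$ steps, and
- stays above height $h(z)-w(n)$ for $n$ steps.

By Proposition 11, $\mathbb P(\mathcal G^c)\le Cn^{-28}$.

Let $Y$ be the height gained in $n$ steps by the free path from $(M_n,n)+\Delta$. On $\mathcal G$, the path from the origin gains height at least $G$ between times $n$ and $n+g$. At time $n+g$ it is therefore at or above $(M_n,n)+\Delta$. By comparison,
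$$H_{2n+g}\ge H_n+Y\quad\text{on }\mathcal G.\tag{15}$$

On $\mathcal G$, the event $\{(M_n,n)=e,\ Y=y\}$ implies both of the following events.

- $(M_n,n)=e$ and $\max_{s\le n}H_s\le h(e)+w(n)$.
- The free path from $e+\Delta$ stays above $h(e+\Delta)-w(n)$ for $n$ steps and gains exactly $y$.

Since $G-1-2w(n)\ge(3n)^{0.501}$, Lemma 5 applies to them with $3n$ in place of $n$. Summing over $e$ gives
$$\mathbb P(Y=y,\ \mathcal G)\le\mathbb P(H_n=y)+\varepsilon_n .$$
There are at most $n+1$ possible values of $y$. So the laws of $Y$ and $H_n$ are within $Cn^{-28}$ in total variation.

Take expectations in (15). Since height increments are bounded by $\kappa$ and $g=O(n^{0.9})$, we obtain, uniformly on $\mathcal U$,
$$\mathbb E_\rho H_{2n}\ge2\,\mathbb E_\rho H_n-Cn^{0.9}.$$
By Theorem 1 and bounded convergence, $\mathbb E_\rho H_n/n\to\lambda(\rho)$. Iterating the last inequality along $n,2n,4n,\dots$ therefore gives constants $C',n_2$ such that
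$$\lambda(\rho)=\sup_{n\ge n_2}\Big(\frac{\mathbb E_\rho H_n}{n}-C'n^{-0.1}\Big),\qquad\rho\in\mathcal U .$$
Each function in the supremum is continuous, so $\lambda$ is lower semicontinuous at $\rho_0$.

Hence $\lambda$ is continuous at every density, and so is $v=m_0+(c+\lambda)(m_1-m_0)$. This proves Theorem 3. ∎
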